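\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sU}{\mathsf U}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
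\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Multi-Frequency Operators with Generic Smooth Potential]
{On the Spectrum of Multi-Frequency Quasiperiodic Schr\"odinger Operators with Generic Smooth Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\Z$ generated by a Diophantine shift of $\T^d$, $d\ge2$, or by a Diophantine skew-shift. We prove that for a generic $C^\infty$ potential, of any size, the spectrum is a Cantor set. Thus the Chulaevsky--Sinai conjecture on interval spectrum, proved by Goldstein, Schlag and Voda for a class of analytic potentials, fails in the sense of Baire category in every class $C^r$, $r\le\infty$. For shifts we deduce that uniform hyperbolicity is dense among smooth $\SL(2,\R)$ cocycles homotopic to a constant.
\end{abstract}

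\maketitle\tableofcontents

\section{Introduction}

The geometry of the spectrum of one-frequency quasiperiodic Schr\"odinger operators is by now well understood, and Cantor spectrum is the rule. It holds for the almost Mathieu operator \cite{AJ09} and, at Diophantine frequencies, for large $C^2$ potentials of cosine type \cite{WZ17}. For analytic potentials with positive Lyapunov exponent it was proved for typical frequencies in \cite{GS11}, and recently for all irrational ones in \cite{GJY26}; see also \cite{HSY26}.

With two or more frequencies the opposite has been expected. Chulaevsky and Sinai \cite{CS89} predicted that a generic smooth potential has no spectral gaps at large coupling (we follow the formulation in \cite{GSV19}). Goldstein, Schlag and Voda \cite{GSV19} confirmed this for an explicit class of analytic potentials, whose genericity among trigonometric polynomials is the subject of \cite{Pia26}. For the skew-shift, intervals in the spectrum were found by Kr\"uger \cite{Kru12}.

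Generic Cantor spectrum has been known in three situations. Avila, Bochi and Damanik \cite{ABD09} proved it for continuous potentials, over shifts and skew-shifts alike; their argument rests on a perturbation theorem that is specific to the $C^0$ topology. KAM theory gives it for small quasiperiodic potentials \cite{Eli92,CG17}. Finally, there are results in which the frequency is perturbed as well \cite{FJ00}. None of these applies to large smooth potentials at a fixed Diophantine frequency, which is the setting of the conjecture. In this paper we show that Cantor spectrum is generic in $C^\infty$, with no restriction on the size of the potential.

The reason for expecting an interval is that a resonance removes only a thin part of a level set of an eigenvalue parametrized by the phase. This reasoning takes for granted that no eigenvalue is nearly constant on an open set of phases. We show that such flat bands are created by arbitrarily small smooth perturbations, precisely because the level sets are large. Many points of one level set can be brought into resonance along a single orbit, and the resonance can be tuned to cancel any number of derivatives. A flat band then gives exponentially strong control over the transfer matrices. It lives on a tiny cube, however, while a gap requires control at every phase. The second half of the proof passes from this local control to a global conjugacy.

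We now fix the notation. Let $\T=\R/\Z$, and let $T:\T^d\to\T^d$ be either the shift
\begin{equation}\label{shift}
Tx=x+\omega,\quad d\ge2,\qquad \|k\cdot\omega\|\ge a|k|^{-b}\quad(0\ne k\in\Z^d),
\end{equation}
or the skew-shift
\begin{equation}\label{skew}
T(x_1,x_2)=(x_1+\omega_1,x_2+x_1),\qquad \|k\omega_1\|\ge a|k|^{-b}\quad(0\ne k\in\Z),
\end{equation}
with some $a,b>0$. For a continuous $V:\T^d\to\R$ let
\[
[H_V(x)\psi](n)=-\psi(n+1)-\psi(n-1)+V(T^nx)\psi(n).
\]
The spectrum $\Sigma_V$ of this operator is the same for all $x$.

\begin{thm}\label{thmA}
Let $T$ be as in \eqref{shift} or \eqref{skew}, and let $r\in\{1,2,\dots,\infty\}$.

\smallskip\noindent
(a) For each $E\in\R$, the set $\{V:E\notin\Sigma_V\}$ is open and dense in $C^r(\T^d,\R)$.

\smallskip\noindent
(b) For $V$ in a residual subset of $C^r(\T^d,\R)$, the spectrum $\Sigma_{\lambda V}$ is a Cantor set for a residual set of couplings $\lambda$ that contains all non-zero rationals.
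\end{thm}

A \emph{cocycle} is a map $A:\T^d\to\SL(2,\R)$. It is \emph{uniformly hyperbolic} if the products $A(T^{n-1}x)\cdots A(x)$ grow exponentially, uniformly in $x$. Over a shift, such a cocycle is homotopic to a constant.

\begin{thm}\label{thmB}
Let $T$ be as in \eqref{shift}. Uniformly hyperbolic cocycles are open and dense among the $C^\infty$ cocycles homotopic to a constant.
\end{thm}

Both results are derived from the next one. Let $S(v)=\left(\begin{smallmatrix}v&-1\\1&0\end{smallmatrix}\right)$, and let $L(V)$ be the Lyapunov exponent of the cocycle $S(V)$. We always work at energy zero, since the energy $E$ is obtained by replacing $V$ with $V-E$. A cocycle is a \emph{smooth coboundary} if it equals $\Phi(Tx)\Phi(x)^{-1}$ with $\Phi\in C^\infty(\T^d,\SL(2,\R))$.

\begin{thm}\label{thmC}
Let $T$ be as in \eqref{shift} or \eqref{skew}. Assume $V\in C^\infty$, $0\in\Sigma_V$, and $L(V)>0$. Then $V$ is a $C^\infty$ limit of potentials $U$ for which $S(U)$ is a smooth coboundary.
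\end{thm}

\begin{remark}
(a) By \cite{GSV19}, the potential $\lambda(\cos2\pi x_1+s\cos2\pi x_2)$, $s\ne0,\pm1$, has interval spectrum over a Diophantine shift when $\lambda$ is large. By Theorem~\ref{thmA}, arbitrarily small $C^\infty$ perturbations of it have Cantor spectrum. More generally, no open condition on a smooth potential can guarantee an interval in the spectrum.

\smallskip\noindent
(b) Genericity is meant in the sense of Baire. We make no claim about measure-theoretic notions of a typical potential, or about gaps with prescribed labels.

\smallskip\noindent
(c) The plan of conjugating to rotations before opening a gap comes from \cite{ABD09}. Building tangencies of high order out of simple ones is an idea of Gonchenko, Shilnikov and Turaev in homoclinic bifurcation theory \cite{GTS07}, and Wang and You \cite{WY13} used flat tangencies to lower the Lyapunov exponent of smooth cocycles. Resonances between two eigenvalues with opposite slopes are the mechanism of \cite{GS11}. Random variations of a smooth potential on small scales were used by Chan \cite{Cha08} and Chulaevsky \cite{Chu12}.
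\end{remark}

Section~\ref{sec:tools} collects the tools. Among them, Lemma~\ref{decay} takes over the role that large deviation estimates play for analytic potentials. In Section~\ref{sec:loc} we find many localized states with a common energy. Theorem~\ref{thmD} in Section~\ref{sec:flat} assembles them into a flat band, and Theorem~\ref{thmE} in Section~\ref{sec:cob} turns a flat band into a coboundary. The main theorems are proved in Section~\ref{sec:main}.

\section{Basic Tools}\label{sec:tools}

We use the following standard facts, see \cite{DF22}. The density of states measure $\cN_V$ is the average over $x$ of the spectral measure of $H_V(x)$ at $\delta_0$. It has no atoms and its support is $\Sigma_V$. The Thouless formula reads $L(V)=\int\log|t|\,d\cN_V(t)$. By Johnson's theorem, $0\notin\Sigma_V$ if and only if $S(V)$ is uniformly hyperbolic. By Shnol's theorem, spectrally almost every energy admits a non-zero polynomially bounded solution.

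In each argument there is one large parameter. Constants, including those implicit in $O(\cdot)$, may depend on everything else. We write $O(N^{-\infty})$ for a quantity that is $O(N^{-K})$ for every $K$.

\subsection{Orbits}
Distances on $\T^d$ are taken in the sup-norm. Let $T_*$ be the linear part of $T$, so that $\|T_*^k\|\le1+|k|$.

\begin{lemma}\label{orbits}
There is an integer $D\ge4$ such that the following hold for all large $n$ and all $x$.

\noindent(a) $\dist(T^jx,x)\ge n^{-D}$ for $0<|j|\le n$.

\noindent(b) An orbit segment of length at least $n^D$ meets every ball of radius $1/n$, and the average over it of a function $g$ is within $\Lip(g)/n$ of $\int g$.

\noindent(c) An orbit segment of length $n$ comes within $n^{-D}$ of a given hyperplane $\{x_i=c\}$ at most twice.
\end{lemma}
\begin{proof}
Part (a) is immediate. The average of $e^{2\pi ik\cdot x}$, $k\ne0$, over $m$ steps is $O(|k|^Cm^{-c})$, by summing a geometric series or by Weyl's inequality. Approximation by Fej\'er means gives the second claim in (b), and the first follows by testing on a bump function and increasing $D$. Part (c) is immediate for a coordinate that moves by a rotation. Let $y_k$ be the second coordinate of $T^kx$ for the skew-shift. For $i<j<k$,
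\[
(k-j)y_i-(k-i)y_j+(j-i)y_k=\tfrac12(j-i)(k-i)(k-j)\,\omega_1\pmod 1 .
\]
Three visits would give $\|l\omega_1\|\le2n^{1-D}$ with $0<l\le n^3$, which is impossible if $D$ is large.
\end{proof}

\subsection{Green's Functions and Schur Complements}
For a potential $v$ on $I=[i,j]\subset\Z$, let $H_I$ be the Dirichlet restriction, $f_I=\det H_I$, and $G_I=H_I^{-1}$. We write $H_I(x)$, etc., when $v(k)=V(T^kx)$. Let $G_I^-=G_I(i,i)$, $G_I^+=G_I(j,j)$, and
\[
\sU(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
\sL(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
\Delta(t)=\begin{pmatrix}t&0\\0&1/t\end{pmatrix}.
\]
The transfer matrix $M_I=S(v(j))\cdots S(v(i))$ has first row $(f_I,-f_{[i+1,j]})$. If $f_I\neq0$, Cramer's rule gives $G_I(i,j)=1/f_I$ and $M_I=\sL(G_I^+)\Delta(f_I)\sU(-G_I^-)$. Solutions of $H\psi=0$ obey Poisson's formula
\[
\psi(k)=G_I(k,i)\psi(i-1)+G_I(k,j)\psi(j+1),\qquad k\in I.
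\]

If $H=\left(\begin{smallmatrix}H_1&K\\K^\top&H_2\end{smallmatrix}\right)$ is symmetric, with Schur complement $J=H_1-KH_2^{-1}K^\top$, then $J^{-1}$ is the upper left block of $H^{-1}$, and
\begin{equation}\label{schur}
\det H=\det J\det H_2,\qquad \|H^{-1}\|\le\|H_2^{-1}\|+\|J^{-1}\|(1+\|KH_2^{-1}\|)^2 .
\end{equation}
Suppose that marked sites $k_1<\dots<k_m$ split an interval $\Lambda$ into non-empty \emph{stretches} $I_0,\dots,I_m$ with $f_{I_j}\ne0$. The Schur complement of $H_\Lambda$ on the marked sites is tridiagonal. Its diagonal entries are $a_j$ and its $(j,j+1)$ entries are $-t_j$, where
\begin{equation}\label{aj}
a_j=v(k_j)-G^+_{I_{j-1}}-G^-_{I_j},\qquad t_j=1/f_{I_j}.
\end{equation}
Since $\sU(-s)S(v)\sL(t)=S(v-s-t)$, we also have
\begin{equation}\label{factor}
M_\Lambda=\sL(G^+_{I_m})\,\Delta(f_{I_m})S(a_m)\Delta(f_{I_{m-1}})\cdots S(a_1)\Delta(f_{I_0})\,\sU(-G^-_{I_0}).
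\end{equation}
The case $\Lambda=[-n,n]$ with the single mark $0$ defines the \emph{effective potential}
\[
\cE_n[V](x)=V(x)-G^+_{[-n,-1]}(x)-G^-_{[1,n]}(x).
\]
To compare it with $a_j$ we use the resolvent identity
\begin{equation}\label{tail}
G^-_{[1,n']}-G^-_{[1,n]}=f_{[1,n]}^{-2}\,G_{[1,n']}(n+1,n+1),\qquad n'>n,
\end{equation}
and its mirror image.

We have $\partial G_I=-G_I(\partial H_I)G_I$ and $\partial\log|f_I|=\tr(G_I\partial H_I)$. Hence, if $\|V\|_{C^r}$, $\|G_I(x)\|$ and the endpoints of $I$ are $N^{O(1)}$, then so are the derivatives of orders $1,\dots,r$ of $G_I$ and of $\log|f_I|$ at $x$. This will be used without further comment.

\subsection{Decay of Green's Functions}
Let $\varphi:\R\to\R$ have total variation $\Var\varphi$. Perturbing a symmetric $n\times n$ matrix $H$ by a matrix of rank $k$ changes $\tr\varphi(H)$ by at most $k\Var\varphi$. A perturbation of norm $\delta$ changes it by at most $n\delta\Lip\varphi$. Cutting a long interval into pieces of length $n$ gives
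\begin{equation}\label{dos}
\Big|\int\frac1n\tr\varphi(H_{[1,n]}(x))\,dx-\int\varphi\,d\cN_V\Big|\le\frac{2\Var\varphi}n .
\end{equation}
For $\eta>0$ let $\rho_\eta(t)=\eta^2/(t^2+\eta^2)$ and
\[
L_\eta(V)=\int\log|t+i\eta|\,d\cN_V(t),\qquad \nu_\eta(V)=\int\rho_\eta\,d\cN_V=\eta\,\partial_\eta L_\eta(V).
\]
Both quantities increase with $\eta$. Moreover, $L_\eta(V)\to L(V)$ as $\eta\to0$, and $|L_\eta(V+W)-L_\eta(V)|\le\|W\|_\infty/\eta$.

\begin{defi}
Let $N$ run through a sequence of integers tending to infinity. A family of potentials $(U_N)$ is \emph{$\gamma$-steady} if it is bounded in $C^1$ and $L_{N^{-s}}(U_N)\to\gamma$ for every $s>0$.
\end{defi}

A constant family $U_N=U\in C^1$ is $L(U)$-steady.

\begin{lemma}\label{steady}
If $(U_N)$ is $\gamma$-steady, then $\nu_{N^{-s}}(U_N)\log N\to0$ for every $s>0$. If in addition $W_N$ is bounded in $C^1$ and $\|W_N\|_\infty\le N^{-c}$, $c>0$, then $(U_N+W_N)$ is $\gamma$-steady.
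\end{lemma}
\begin{proof}
The function $s\mapsto L_{N^{-s}}$ is convex and non-increasing, with derivative $-\nu_{N^{-s}}\log N$. If such functions converge to a constant on $(0,c)$, then their derivatives tend to zero on $(0,\infty)$, and so they converge to that constant on $(0,\infty)$. This applies to both families.
\end{proof}

\begin{lemma}\label{decay}
Let $(U_N)$ be $\gamma$-steady, and fix $c,K>0$. Uniformly in $x$ and in intervals $\Lambda$ with $|\Lambda|\ge N^c$ and $\|G_\Lambda(x)\|\le N^K$, we have
\[
|f_\Lambda(x)|=e^{(\gamma+o(1))|\Lambda|},\qquad |G_\Lambda(x;i,j)|\le e^{-(\gamma-o(1))|i-j|}\quad\text{if }|i-j|\ge N^c .
\]
\end{lemma}
\begin{proof}
Let $\eta=N^{-c/(5D)}$ and $l(t)=\min(\log|t+i\eta|,C_0)$, with $C_0$ so large that the truncation has no effect for $|t|\le2+\sup_N\|U_N\|_\infty$. We claim that for $\varphi\in\{l,\rho_\eta\}$ and every interval $I$ with $|I|\ge N^c$,
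\begin{equation}\label{unif}
|I|^{-1}\tr\varphi(H_I(x))=\int\varphi\,d\cN_{U_N}+O(\eta).
\end{equation}
Indeed, let $n=\lceil\eta^{-2}\rceil$ and $g=n^{-1}\tr\varphi(H_{[1,n]})$. The supremum and the variation of $\varphi$ are $O(\log N)$, and $\Lip g=O(\eta^{-3})$. Cut $I$ into pieces of length $n$ in the $n$ possible ways and average. This shows that the left side of \eqref{unif} is $|I|^{-1}\sum_{k\in I}g(T^kx)+O(\eta)$. Lemma~\ref{orbits}(b) and \eqref{dos} prove the claim. The upper bound on $|f_\Lambda|$ follows.

Now let $I=[i,j]\subset\Lambda$, $|I|\ge N^c$. By continuity we may assume that $H_{\Lambda\setminus I}$ is invertible. The Schur complement $\tilde H$ of $H_\Lambda$ on $I$ differs from $H_I$ in at most two diagonal entries. We have $G_\Lambda(i,j)=1/\det\tilde H$, and the eigenvalues $t$ of $\tilde H$ satisfy $|t|\ge N^{-K}$. For such $t$,
\[
\log|t|\ge l(t)-C(\log N)\rho_\eta(t),
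\]
as one sees by treating $|t|\ge\eta$ and $|t|<\eta$ separately. Sum over the eigenvalues, replace $\tilde H$ by $H_I$, and use \eqref{unif}:
\[
\log|\det\tilde H|\ge|I|\big(L_\eta(U_N)-C(\nu_\eta(U_N)+\eta)\log N\big)-C\log N .
\]
By Lemma~\ref{steady} the right side is $(\gamma-o(1))|I|$. This bounds $G_\Lambda(i,j)$, and the case $I=\Lambda$ gives the lower bound on $|f_\Lambda|$.
\end{proof}

\subsection{Random Perturbations}
Let $\Xi_n$ be the convolution of white noise on $\T^d$ with a fixed smooth bump, rescaled to have support of diameter less than $n^{-D}$ and normalized in $L^2$. This is a smooth stationary Gaussian field of variance one. By the Sobolev embedding,
\begin{equation}\label{sob}
\mathbb E\|\Xi_n\|_{C^q}\le C_q\,n^{D(q+d)} .
\end{equation}
Its jets at points with mutual distances at least $n^{-D}$ are independent. By Lemma~\ref{orbits}(a), this applies to $n+1$ consecutive points of an orbit. By stationarity, $\partial_{x_d}\Xi_n(x)$ is independent of $\Xi_n(x)$, and its variance is at least one for large $n$.

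We also need spectral averaging \cite{SW86}. If $v(k)$ has density at most $1/\delta$ conditionally on the other values of $v$, then for any Borel set $X\subset\R$ determined by these other values,
\begin{equation}\label{wegner}
\mathbb E\,\langle\delta_k,1_X(H_I)\delta_k\rangle\le\mathbb E|X|/\delta .
\end{equation}
Summing over $k\in I$ gives Wegner's estimate $\mathbb E\tr1_X(H_I)\le|I||X|/\delta$ for fixed $X$.

\section{Localized States Along a Level Set}\label{sec:loc}

The purpose of this section is to find many localized states at one energy whose velocities do not lie in an open half-space.

\begin{defi}
A point $y\in\T^d$ is \emph{regular} for $U$ if $H_U(y)\psi=0$ has an exponentially decaying solution with $\psi(0)=1$, and $\|G_{[1,n]}(y)\|+\|G_{[-n,-1]}(y)\|\le n^{O(1)}$ for large $n$. Its \emph{velocity} is
\[
u(y)=\sum_k\psi(k)^2\,\nabla(U\circ T^k)(y).
\]
\end{defi}

Let $\Pi$ be the orthogonal projection onto the fixed space of $T_*$. This space is $\R^d$ for the shift and the $x_2$-axis for the skew-shift. Finitely many vectors of a space $F$ \emph{positively span} $F$ if every vector of $F$ is a combination of them with positive coefficients. This is an open condition.

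\begin{prop}\label{states}
Assume $V\in C^\infty$, $0\in\Sigma_V$, $L(V)>0$, and $q\ge2$. Arbitrarily close to $V$ in $C^q$ there is a potential $U$ with $L(U)>0$ and the following property. There exist a subspace $F_0\ne0$, an integer $s$, and infinitely many $s$-tuples of regular points, all on distinct orbits, such that the vectors $\Pi u(y)$ of each tuple positively span $F_0$.
\end{prop}
\begin{proof}
Let $B=D(q+d)+3$ and $U=V+\sum_{n\ge n_0}n^{-B}\Xi_n$, with independent fields. By \eqref{sob}, $\|U-V\|_{C^q}\le1/n_0$ with probability tending to one as $n_0\to\infty$. In that case $\cJ=(-2/n_0,2/n_0)$ meets $\Sigma_U$, so $\cN_U(\cJ)>0$. The required potential will be $U-E$ for some $E\in\cJ$.

\smallskip\noindent\emph{Step 1: the exponent stays positive.}
Let $\cN^n$ be the average over $x$ of the normalized eigenvalue counting measure of $H_{[1,n]}(x)$. Outside a set of pairs $(x,x')$ of measure $O(n^{2-dD})$, the two orbit segments of length $n$ are $n^{-D}$ apart. For such a pair, condition on the potential along the segment of $x'$ and on all fields other than $\Xi_n$. Wegner's estimate gives
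\[
\mathbb E\,(\cN^n\times\cN^n)\{|t-t'|\le n^{-B-5}\}\le Cn^{-5}.
\]
So, with probability $1-O(n_0^{-2})$, we have $\cN^n(X)\le1/n$ for all $n\ge n_0$ and all intervals $X$ of length $n^{-B-5}$. By \eqref{dos}, $\cN_U(X)\le5/n$. Hence $\nu_\eta(U-E)\le C\eta^{1/(B+6)}$ for all $E$ and all $\eta\le\eta_0:=n_0^{-B-6}$. Integration gives $L(U-E)\ge L_{\eta_0}(U-E)-C/n_0$. By Lemma~\ref{steady} with $N=n_0$, the right side tends to $L(V)$, uniformly in $E\in\cJ$. We fix a large $n_0$, so that $L(U-E)>0$ on $\cJ$.

\smallskip\noindent\emph{Step 2: absence of resonances.}
Fix $x$ and let $K=B+10$. Almost surely, the following hold for all large $n$.
\begin{enumerate}
\item[(i)] For disjoint intervals $I,I'\subset[-n,n]$, the spectra of $H_I(x)$ and $H_{I'}(x)$ are at least $n^{-K}$ apart.
\item[(ii)] If $H_{[-n,n]}(x)\phi=E'\phi$, $\|\phi\|=1$, and $|\phi(0)|\ge1/n$, then
\[
\dist(E',\spec H_{[-n,n]\setminus\{0\}}(x))\ge n^{-K},\qquad \Big|\sum_k\phi(k)^2\partial_{x_d}U(T^kx)\Big|\ge n^{-K}.
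\]
\end{enumerate}
To see this, condition on all fields other than $\Xi_{2n}$. By Wegner's estimate, (i) fails with probability $O(n^{B+6-K})$. Apply \eqref{wegner} with $k=0$ to the $n^{-K}$-neighborhood of $\spec H_{[-n,n]\setminus\{0\}}$. It shows that the first bound in (ii) fails with probability $O(n^{B+3-K})$. Given the values $U(T^kx)$, $|k|\le n$, the sum in (ii) is Gaussian with variance at least $(2n)^{-2B}/(2n+1)$, for each of the $2n+1$ eigenvectors. So the second bound fails with probability $O(n^{B+2-K})$. Now use the Borel--Cantelli lemma. By Fubini's theorem we can fix $U$ as in Step~1 so that, for almost every $x$, (i) and (ii) hold for large $n$.

\smallskip\noindent\emph{Step 3: localization.}
Take such an $x$. We first argue as in \cite{DK89}. Let $\psi\ne0$ be a polynomially bounded solution at an energy $E\in\cJ$. Then $\dist(E,\spec H_{[-n,n]})<n^{-K-1}$ for all large $n$. Otherwise Lemma~\ref{decay} for $U-E$ and Poisson's formula would give $\psi(0)=\psi(1)=0$. By (i), $E$ is at distance at least $(3n)^{-K}/2$ from the spectra on $\pm[n+1,3n]$. Lemma~\ref{decay} and Poisson's formula on these intervals show that $\psi$ decays exponentially. Thus $H_U(x)$ has pure point spectrum in $\cJ$.

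Suppose $\|\psi\|=1$ and $\psi(0)\ne0$. Up to an error $O(e^{-cn})$, $\psi$ is a combination of eigenvectors of $H_{[-n,n]}$ with eigenvalues within $e^{-cn}$ of $E$. For large $n$ one of them, $\phi$, has $|\phi(0)|\ge1/n$. The first bound in (ii) shows that $x$ is regular for $U-E$. By interlacing, it also shows that $\phi$ is the only eigenvector in this window. So $\psi=\pm\phi+O(e^{-cn})$, and by the second bound the vector
\[
\hat u(x,E):=\sum_k\psi(k)^2\,\Pi\nabla U(T^kx)=\psi(0)^2\,\Pi u(x)
\]
has non-zero last coordinate $\hat u_d$.

\smallskip\noindent\emph{Step 4: choice of the energy.}
Let $\mu_x$ be the spectral measure of $H_U(x)$ at $\delta_0$, and let $d\mu=d\mu_x(E)\,dx$ on $\T^d\times\cJ$. This measure is non-zero and is carried by the pairs $(x,E)$ just considered. The atoms of $\mu_x$ can be enumerated measurably. By Lusin's theorem, $\mu$ is therefore carried by countably many graphs $E=E(x)$ over compact sets on which $E(x)$ and $\psi_x\in\ell^2$ are continuous. On such a set,
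\[
(E(x')-E(x))\langle\psi_x,\psi_{x'}\rangle=\sum_k\big(U(T^kx')-U(T^kx)\big)\psi_x(k)\psi_{x'}(k).
\]
For $x'=x+te_d$ this gives $E(x')-E(x)=(\hat u_d+o(1))t$, uniformly as $t\to0$. So $E(x)$ is locally bi-Lipschitz on lines parallel to $e_d$. It follows that the image of $\mu$ under $(x,E)\mapsto(x_1,\dots,x_{d-1},E)$ is absolutely continuous. Since $d\ge2$, the conditional measures $\mu^E$ of $\mu$ given $E$ have no atoms, for almost every $E$.

Differentiation along the range of $\Pi$ commutes with $T$. So, for a polynomial $P$, cyclicity of the trace per unit volume gives
\[
0=\int\Pi\nabla\langle\delta_0,P(H_U(x))\delta_0\rangle\,dx=\iint P'(E)\,\Pi\nabla U(x)\,d\mu_x(E)\,dx .
\]
Here $P'$ may then be replaced by any bounded Borel function $\varphi$ supported in $\cJ$. Substitute $T^kx$ for $x$ in the $k$-th term of $\hat u$ and use $\sum_k\psi(k)^2=1$. We get
\[
\int\varphi(E)\,\hat u\,d\mu=\int\varphi(E)\,\Pi\nabla U(x)\,d\mu=0 .
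\]
Hence there is $E\in\cJ$ such that $\mu^E$ is a non-atomic probability measure, carried by regular points of $U-E$ with $\hat u\ne0$, and $\int\hat u\,d\mu^E=0$.

Let $Z$ be the support of the distribution of $\hat u$ under $\mu^E$, and let $F_0$ be its span. A linear functional that is non-negative on $Z$ has mean zero, so it vanishes on $F_0$. Therefore some $s$ vectors of $Z$ positively span $F_0$. Each neighborhood in $F_0$ of each of them contains $\hat u(y,E)$ for uncountably many regular $y$. Since orbits are countable, the tuples can be chosen one after another.
\end{proof}

\begin{lemma}\label{regular}
Let $U\in C^2$, $L(U)>0$, and let $y_1,\dots,y_m$ be regular points on distinct orbits. There are $c,K>0$ such that for large $n$:

\noindent(a) $\cE_n[U](y_j)$, $\nabla\cE_n[U](y_j)-u(y_j)$, and $1/f_{\pm[1,n]}(y_j)$ are $O(e^{-cn})$;

\noindent(b) the points $T^ky_j$, $|k|\le n$, $1\le j\le m$, are $n^{-K}$-separated.
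\end{lemma}
\begin{proof}
(a) Let $\psi_j$ be the solution attached to $y_j$. Let $\phi$ solve $H_{[-n,n]}\phi=\cE_n\delta_0$, $\phi(0)=1$. Then $\cE_n=\langle\phi,H_{[-n,n]}\phi\rangle$ and $\nabla\cE_n=\sum_k\phi(k)^2\nabla(U\circ T^k)$. By Poisson's formula, $\phi-\psi_j=O(e^{-cn})$ at the phase $y_j$. This gives the first two bounds, and Lemma~\ref{decay} gives the third.

(b) On a single orbit use Lemma~\ref{orbits}(a). Let $n^{K_0}$ bound the Green's functions in the definition of regularity. Suppose that $\dist(T^ky_i,T^{k'}y_j)\le n^{-K_0-2}$ with $i\ne j$, and let $l=k-k'$. The vector $\psi_j(\cdot-l)-\psi_j(-l)\psi_i$ vanishes at $0$, and $H_{[-3n,3n]\setminus\{0\}}(y_i)$ maps its restriction to a vector of norm $O(n^{-K_0-1})$. So this restriction is $O(1/n)$. At the site $l$ we get $\psi_j(-l)\psi_i(l)=1+O(1/n)$, and hence $l$ is bounded. But $\dist(T^ly_i,y_j)=O(1/n)$. This is impossible for large $n$, because the orbits are distinct.
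\end{proof}

\section{From Localized States to Flat Bands}\label{sec:flat}

\begin{defi}
Let $r,\kappa\ge1$ be integers. A family $(U_N)$ of $C^\infty$ potentials is \emph{$(r,\kappa)$-flat} if it is bounded in $C^r$, is $\gamma$-steady for some $\gamma>0$, and has the following property. There are integers $n=n(N)\le N$ and closed cubes $\cB=\cB(N)$ of side $N^{-2}$ such that, uniformly on $\cB$,
\begin{equation}\label{flat}
\|G_{\pm[1,n]}\|\le N,\qquad 1/f_{\pm[1,n]}=O(N^{-\infty}),\qquad \|\cE_n[U_N]\|_{C^r(\cB)}\le N^{-\kappa}.
\end{equation}
\end{defi}

\begin{thm}\label{thmD}
Assume $V\in C^\infty$, $0\in\Sigma_V$, and $L(V)>0$. For all $r,\kappa$, every $C^r$ neighborhood of $V$ contains an $(r,\kappa)$-flat family.
\end{thm}

Let $p=\kappa+2r+1$ and $q=p+2$. Throughout the section $U$ is a potential given by Proposition~\ref{states}, and $\gamma=L(U)$. We will perturb $U$ so that the effective potential has vanishing $p$-jet at some point. We first solve the algebraic problem that arises in the limit.

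\subsection{The Model Problem}
We place regular points $y_j$, taken from distinct orbits, at positions $j=1,2,\dots$. To the point at position $j$ we attach a vector $v_j$ in a space $F$:
\begin{align*}
v_j&=u(y_j),&F&=F_0&&\text{for the shift},\\
v_j&=u_2(y_j)\,(j,1),&F&=\R^2&&\text{for the skew-shift}.
\end{align*}
There is an $s$ such that
\begin{itemize}
\item[$(*)$] any $s$ positions can be filled with unused points whose vectors positively span $F$.
\end{itemize}
For the shift this is Proposition~\ref{states}. For the skew-shift the proposition provides infinitely many points with either sign of the coordinate $u_2$, and we take $s=3$ and the signs $+,-,+$.

Let $\cR$ be the ring of $p$-jets at $\xi=0$ of functions of $\xi\in\R^d$, and let $\cA\subset\cR$ be the space of affine functions. Given parameters $\beta_i\in\R$, $c_i>0$, $w_i\in F^\perp$, let
\begin{equation}\label{bi}
b_i(\xi)=\beta_i+(c_iv_{2i-1}+w_i)\cdot\xi,\qquad 1\le i\le m .
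\end{equation}
Let $H^b$ be the Schr\"odinger matrix on $[1,m]$ with potential $b_i$, and let $f^b_I$ be its Dirichlet determinants.

\begin{lemma}\label{model}
One can choose $m\ge2$, points $y_1,\dots,y_{2m-1}$, and a value of the parameters at which $f^b_{[2,m]}(0)\ne0$ and the map
\[
(\beta_i,c_i,w_i)_{i\le m}\longmapsto f^b_{[1,m]}/f^b_{[2,m]}\in\cR
\]
vanishes and is a submersion.
\end{lemma}
\begin{proof}
We have $S(b)=\sU(b)S(0)$ and $S(0)^4=I$. So the finite products of matrices $S(b)$, $b\in\cA$, form a group, which contains $\sU(b)$ and $\sL(b)$ for $b\in\cA$. The Lie algebra generated by these one-parameter subgroups contains $\cA\otimes\mathfrak{sl}_2$. Since $[\mathfrak{sl}_2,\mathfrak{sl}_2]=\mathfrak{sl}_2$ and $\cA$ generates $\cR$, it equals $\cR\otimes\mathfrak{sl}_2$. The Lie group $\SL(2,\cR)$ is connected, so each of its elements is such a product. By Sard's theorem, one of the product maps $\cA^k\to\SL(2,\cR)$ is a submersion at some point. By appending further factors we make its value there equal to $S(0)$.

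Next, $S(b)S(0)S(b')=-S(b+b')$. Up to sign, we can thus replace each factor $S(b)$ by $s$ factors whose arguments add up to $b$, separated by $s-1$ factors $S(0)$. Let $m$ be the total number of factors. The $i$-th factor from the right corresponds to the position $2i-1$. Fill each group of $s$ positions according to $(*)$, and fill all other positions arbitrarily. The sum of the functions \eqref{bi} over one group is then a surjective submersion from its parameters onto $\cA$. So the product equals $\pm S(0)$ for some value of the parameters of the groups, and is a submersion there. By the implicit function theorem this remains true when the arguments $0$ of the separating factors are replaced by sufficiently small functions of the form \eqref{bi}.

Finally, if $X=S(b_m)\cdots S(b_1)$, then $f^b_{[1,m]}/f^b_{[2,m]}=-X_{11}/X_{12}$. This function of $X$ maps $\pm S(b)$ to $b$ for every $b\in\cR$. Hence it vanishes at $\pm S(0)$ and is a submersion there.
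\end{proof}

\subsection{Proof of Theorem \ref{thmD}}
Fix $m$ and $y_j$ as in Lemma~\ref{model}. The parameters will range over a small closed ball around the value found there, and all estimates are uniform in them. The large parameter is an integer $\ell$.

\smallskip\noindent\emph{Step 1: moving the states to one orbit.}
Let $n=\lfloor\log^2\ell\rfloor$. By Lemma~\ref{orbits}(b) there are $k_j\in[j\ell,j\ell+\sqrt\ell\,]$ such that $z_j=T^{k_j}0$ is within $\ell^{-1/(3D)}$ of $y_j$. By Lemma~\ref{regular}(b), the balls of radius $n^{-K}/3$ around the points $T^kz_j$, $|k|\le n$, are disjoint. Take bumps $\chi_{j,k}$ adapted to these balls and equal to one near their centers. Set
\[
U_1(x)=U(x)+\sum_{j,k}\chi_{j,k}(x)\big(U(x+T^ky_j-T^kz_j)-U(x)\big).
\]
Then $\|U_1-U\|_{C^{q-1}}\le\ell^{-c}$. Moreover, $U_1(T^k(z_j+h))=U(T^k(y_j+h))$ for $|k|\le n$ and small $h$. So the bounds of Lemma~\ref{regular}(a), and the bounds $\|G_{\pm[1,n]}\|\le n^{O(1)}$, hold for $U_1$ at $z_j$. Note that $e^{-cn}=O(\ell^{-\infty})$.

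\smallskip\noindent\emph{Step 2: removing all other resonances.}
Mark the sites $k_1,\dots,k_{2m-1}$ in $\Lambda=k_1+[-\ell^2,\ell^2]$, and let $I_0,\dots,I_{2m-1}$ be the stretches. Let $B=20D(q+d)$, $\eta=\ell^{-B-3}$, and $U_2=U_1+\ell^{-B}\Xi_{\ell^3}$. With probability tending to one,
\begin{equation}\label{U2}
\|U_2-U_1\|_{C^q}\le\ell^{-4B/5},\qquad \max_j\|G_{I_j}(0)\|\le1/\eta,\qquad \nu_\eta(U_2)\le\ell^{-2}.
\end{equation}
The first bound follows from \eqref{sob} and the second from Wegner's estimate. For the third, Wegner's estimate and \eqref{dos} on $[1,\ell^3]$ give $\mathbb E\,\nu_\eta(U_2)=O(\ell^{-3})$. Fix such a $U_2$.

Let $J(h)$ be the Schur complement of $H_\Lambda(h)$ on the marked sites, for phases $h$ near $0$. Its entries $a_j(h)$, $-t_j(h)$ are given by \eqref{aj}. The family $U_2$, indexed by $\ell$, is $\gamma$-steady by Lemma~\ref{steady}. So Lemma~\ref{decay} gives
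\begin{equation}\label{tj}
|f_{I_j}(0)|=e^{(\gamma+o(1))|I_j|},\qquad |t_j(0)|=e^{-(\gamma+o(1))\ell}\quad(1\le j\le2m-2),
\end{equation}
where the first estimate holds for all stretches. The derivatives at $0$ of orders $1,\dots,p$ of $a_j$ and $\log|t_j|$ are $\ell^{O(1)}$. By \eqref{tail}, the $1$-jets at $0$ of $a_j(h)$ and $\cE_n[U_2](T^{k_j}h)$ differ by $O(\ell^{-\infty})$. Let $\tilde u_j=(T_*^{k_j})^\top u(y_j)$. Step~1 and \eqref{U2} give
\[
|a_j(0)|+|\nabla a_j(0)-\tilde u_j|\le\ell^{-3B/5}.
\]

\smallskip\noindent\emph{Step 3: tuning.}
Near each $z_j$ we add to $U_2$ an affine function, cut off at radius $\ell^{-4D}$. By Lemma~\ref{orbits}(a), the support contains no other point $T^k0$, $k\in\Lambda$. For small $h$, the only effect on $J(h)$ is therefore to add an affine function to $a_j(h)$. In this way we can prescribe $a_j(0)$ and $\nabla a_j(0)-\tilde u_j$ to be any quantities of size $O(\ell^{-B})$. The resulting potential $U_3$ satisfies $\|U_3-U_2\|_{C^q}\le1/\ell$.

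Let $\eps=e^{-3\gamma\ell/2}$. With all functions evaluated at $h=0$, we prescribe
\begin{align*}
a_{2i}&=\eps^{-1}\sqrt{c_ic_{i+1}}\;t_{2i-1}t_{2i},&\nabla a_{2i}&=\tilde u_{2i},\\
a_{2i-1}&=\frac{\eps\beta_i}{c_i}+\frac{t_{2i-2}^2}{a_{2i-2}}+\frac{t_{2i-1}^2}{a_{2i}},&\nabla a_{2i-1}&=\tilde u_{2i-1}+\ell^{-B}\frac{w_i}{c_i}.
\end{align*}
Here and below the terms containing $a_0$ or $a_{2m}$ are omitted. By \eqref{tj}, $|a_{2i}(0)|=e^{-(\gamma/2+o(1))\ell}$, and the quotients $t^2/a$ above have size $\eps e^{o(\ell)}$. So these values are admissible.

\smallskip\noindent\emph{Step 4: the limit.}
Let $\hat J$ be the Schur complement of $J$ on the odd positions. Its entries are
\[
\hat J_{ii}=a_{2i-1}-\frac{t_{2i-2}^2}{a_{2i-2}}-\frac{t_{2i-1}^2}{a_{2i}},\qquad \hat J_{i,i+1}=-\frac{t_{2i-1}t_{2i}}{a_{2i}} .
\]
For the shift, let $P$ be the identity on $F$ and multiplication by $\ell^B$ on $F^\perp$. For the skew-shift, let $P=\diag(1/\ell,1)$. In both cases $P\tilde u_j\to v_j$. Substitute $h=\eps P\xi$. As $p$-jets in $\xi$, the ratios $t_j/t_j(0)$ and $a_{2i}/a_{2i}(0)$ are $1+O(e^{-\gamma\ell/2})$, and
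\[
a_{2i-1}=a_{2i-1}(0)+\eps\,(v_{2i-1}+w_i/c_i)\cdot\xi+o(\eps).
\]
Consequently, as $p$-jets,
\begin{equation}\label{limit}
\eps^{-1}\diag(\sqrt{c_i})\,\hat J(\eps P\xi)\,\diag(\sqrt{c_i})\longrightarrow H^b(\xi).
\end{equation}

Let a prime denote deletion of the first row and column. Since $f^b_{[2,m]}(0)\ne0$, we have $\|\hat J'(0)^{-1}\|=O(1/\eps)$. Apply \eqref{schur}, first to $J'$ and then to the operator on $k_1+[1,\ell^2]$, and use \eqref{U2} and \eqref{tj}. We get $\|J'(0)^{-1}\|=O(1/\eps)$ and, for the potential $U_3$,
\begin{equation}\label{buffer}
\|G_{\pm[1,\ell^2]}(z_1)\|\le\ell^{O(1)}/\eps,\qquad |f_{\pm[1,\ell^2]}(z_1)|\ge e^{\gamma\ell^2/2}.
\end{equation}
For the minus sign these are just the bounds on the stretch $I_0$.

The Schur complement of $\hat J(h)$ on its first position is $\cE_{\ell^2}[U_3](T^{k_1}h)$. By \eqref{limit}, the $p$-jet of $c_1\eps^{-1}\cE_{\ell^2}[U_3](T^{k_1}(\eps P\xi))$ converges to $f^b_{[1,m]}/f^b_{[2,m]}$. It depends continuously on the parameters, and the convergence is uniform. By Lemma~\ref{model} and Brouwer's theorem, for large $\ell$ we can choose the parameters so that
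\begin{equation}\label{jet}
\text{the $p$-jet of $\cE_{\ell^2}[U_3]$ at $z_1$ vanishes.}
\end{equation}

\smallskip\noindent\emph{Step 5: flatness.}
Let $N=\lceil e^{2\gamma\ell}\rceil$, and let $\cB$ be the cube of side $N^{-2}$ centered at $z_1$. The first bound in \eqref{buffer} is $N^{3/4+o(1)}$, so \eqref{buffer} holds on all of $\cB$ up to a factor of two. Since $U_3$ is bounded in $C^{p+1}$, the derivatives of $\cE_{\ell^2}[U_3]$ of order $p+1$ are at most $N^{p+2}$ on $\cB$. By \eqref{jet} and Taylor's formula,
\[
\|\cE_{\ell^2}[U_3]\|_{C^r(\cB)}\le CN^{p+2-2(p+1-r)}=CN^{-\kappa-1}.
\]
Thus \eqref{flat} holds with $n(N)=\ell^2$, with room to spare.

It remains to check steadiness with respect to $N$. By Lemma~\ref{steady} with respect to $\ell$, we have $L_\eta(U_3)\to\gamma$. The support of $U_3-U_2$ has measure $O(\ell^{-4Dd})$, so the rank bound for traces and \eqref{U2} give $\nu_\eta(U_3)\le2\ell^{-2}$. Hence, for every fixed $s>0$ and large $\ell$,
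\[
0\le L_\eta(U_3)-L_{N^{-s}}(U_3)\le2\ell^{-2}s\log N\longrightarrow0 .
\]
Let $U_N$ be a $C^\infty$ function sufficiently close to $U_3$ in $C^r$. Then $(U_N)$ is $(r,\kappa)$-flat, and $U_N\to U$ in $C^r$. Since $U$ was arbitrarily close to $V$, the theorem follows.\qed

\section{From Flat Bands to Coboundaries}\label{sec:cob}

\begin{thm}\label{thmE}
Let $r\ge1$, $\kappa=r(10D)^9$, and let $(U_N)$ be $(r,\kappa)$-flat. For large $N$ there are $C^\infty$ potentials $U_N^*$ such that $S(U_N^*)$ is a smooth coboundary and $\|U_N^*-U_N\|_{C^r}\to0$.
\end{thm}

We cut the orbits into blocks and use the flat band to prescribe the transfer matrix of a block. This works for all blocks outside a bounded number of short intervals in each long window. When the prescribed matrix is the identity, the damage done by the exceptions is exponential only in the length of a block. We repair it by prescribing other matrices on a much longer run of blocks.

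\subsection{Blocks}
Let $N_k=N^{(10D)^k}$, so that $N^\kappa=N_9^r$. Let $U'=U_N+\delta\,\Xi_{N_7}$, with $\delta=N^{-K}$. By \eqref{sob} we can fix $K$ so that $\|U'-U_N\|_{C^r}\le N^{-\kappa-3r-3}$ with probability tending to one. Then $U'$ is $\gamma$-steady and satisfies \eqref{flat} up to a factor of two.

Let $\eta=(\delta N_7^{-5})^{d+1}$. We can also require that
\begin{equation}\label{few}
\begin{gathered}\text{for every $x$, there are at most $d$ disjoint intervals $I\subset[1,N_7]$}\\ \text{such that $H_I(x)$ has an eigenvalue in $[-\eta,\eta]$.}\end{gathered}
\end{equation}
Indeed, it suffices to check this with $2\eta$ in place of $\eta$ for $x$ in a net of mesh $\eta N_7^{-2}$. By Wegner's estimate and independence, the probability of failure is at most $C(N_7^2/\eta)^d(N_7^3\eta/\delta)^{d+1}=CN_7^{-2}$. Fix such a $U'$. In this section $G_I$, $f_I$, $a_j$ and $\cE_n$ refer to $U'$.

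Let $\cQ$ be a closed cube of side $1/N_2$, with first return time $R(x)$ and return map $\tau$. By Lemma~\ref{orbits}, $N_1^2\le R\le N_3$. The \emph{block} of $x\in\cQ$ is the segment $T^kx$, $0\le k<R(x)$. The blocks partition $\T^d$. For $j=1,\dots,5$, mark the first time $k_j(x)\ge(2j-1)R/10$ at which the orbit of $x$ is in $\cB$. By Lemma~\ref{orbits}(b), $k_j=(2j-1)R/10+O(N_1)$. Let $I_0,\dots,I_5$ be the stretches of $[0,R-1]$.

We need two cutoffs. Fix a smooth $\zeta:\R\to[0,1]$ that vanishes on $(-\infty,1/4]$ and equals one on $[1/2,\infty)$. Let $\theta_0:\T^d\to[0,1]$ be smooth, vanish on the $4d$ hyperplanes containing the faces of $\cB$ and $\cQ$, and equal one outside their $1/N_8$-neighborhood. We take its derivatives of order $k$ to be $O(N_8^k)$. Let
\[
\theta_1=\prod_{k=0}^{N_3}\theta_0\circ T^k,\qquad \cO=\cQ\cap\{\theta_1>0\}.
\]
The set $\cO$ is open in $\T^d$, and $R,k_1,\dots,k_5$ are locally constant on it. On $\cO$ let
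\[
\theta=\theta_1\cdot\zeta\Big(2-\eta^2N_3^{-1}\sum_{j=0}^5\|G_{I_j}\|_{\rm HS}^2\Big).
\]
We set $\theta=0$ where some $H_{I_j}$ is singular, and also outside $\cO$. The function $\theta$ is smooth on $\cO$, with $C^r$ norm $N^{O(1)}$, and $\{\theta\ge1/4\}$ is a compact subset of $\cO$. Where $\theta>0$, we have $\|G_{I_j}\|\le N^{O(1)}$. The block of $x$ is called \emph{good} if $\theta(x)=1$.

\begin{lemma}\label{sparse}
An orbit segment of length at most $N_7$ is covered by good blocks contained in it and by $O(1)$ intervals of length $O(N_3)$.
\end{lemma}
\begin{proof}
There are at most two incomplete blocks. A block with $\theta_1\ne1$ lies within $N_3$ steps of a visit to the $1/N_8$-neighborhood of one of the hyperplanes. By Lemma~\ref{orbits}(c), at most $8d$ such visits are relevant. Any other block that is not good contains a stretch with an eigenvalue in $[-\eta,\eta]$. By \eqref{few}, there are at most $d$ of these.
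\end{proof}

Call a smooth map $Y:\T^d\to\SL(2,\R)$, depending on $N$, \emph{admissible} if $\|Y\|_{C^r}\le N^{O(1)}$ and $|Y_{11}|\ge1/2$.

\begin{lemma}\label{control}
For admissible $Y$ there is $U^Y\in C^\infty$ with $\|U^Y-U'\|_{C^r}\to0$ whose transfer matrix over the block of $x$ is $Y(x)$ whenever $\theta(x)\ge1/2$. The values of $U^Y$ on the block of $x$ depend on $Y$ only through $Y(x)$.
\end{lemma}
\begin{proof}
Let $\theta(x)>0$. Define $\lambda_1=f_{I_0}$ and $\lambda_{j+1}=f_{I_j}/\lambda_j$ for $1\le j\le5$. The two outer stretches have length $(1/10+o(1))R$, and the four inner ones have length $(1/5+o(1))R$. By Lemma~\ref{decay},
\[
|\lambda_j|=e^{(\gamma/10+o(1))R}\quad(j\le5),\qquad|\lambda_6|=e^{o(R)}.
\]
Adding numbers $w_j$ to the potential at the marked sites replaces $a_j$ by $a_j+w_j$. Since $\Delta(\lambda)S(a)\Delta(\lambda)=S(\lambda^2a)$, formula \eqref{factor} shows that the transfer matrix of the block becomes
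\[
\sL(G_{I_5}^+)\,\Delta(\lambda_6)\,S(b_5)\cdots S(b_1)\,\sU(-G^-_{I_0}),\qquad b_j=\lambda_j^2(a_j+w_j).
\]
So we want $S(b_5)\cdots S(b_1)$ to equal $X:=\Delta(\lambda_6)^{-1}\sL(-G^+_{I_5})\,Y\,\sU(G^-_{I_0})$. Note that $X_{11}=Y_{11}/\lambda_6\ne0$, and that
\[
S(0)S(b_4)S(b_3)S(b_2)S(0)=\begin{pmatrix}b_3&b_2b_3-1\\1-b_3b_4&*\end{pmatrix}.
\]
A solution is therefore given by
\[
b_1=b_5=0,\qquad b_2=\frac{1+X_{12}}{X_{11}},\qquad b_3=X_{11},\qquad b_4=\frac{1-X_{21}}{X_{11}} .
\]
These functions of $x$ and their derivatives up to order $r$ are at most $e^{o(R)}$. Hence $b_j/\lambda_j^2$ is $O(N^{-\infty})$ in $C^r$ on $\{\theta>0\}$. By \eqref{tail} and \eqref{flat}, the same is true of $\cE_n(T^{k_j}x)-a_j(x)$.

For $x\in\cQ$ define
\[
w_j(x)=-\zeta(\theta_1(x))\,\cE_n(T^{k_j}x)+\zeta(\theta(x))\Big(\cE_n(T^{k_j}x)-a_j(x)+\frac{b_j(x)}{\lambda_j(x)^2}\Big).
\]
Let $U^Y(T^{k_j}x)=U'(T^{k_j}x)+w_j(x)$, and let $U^Y=U'$ at unmarked points. The functions $w_j$ are smooth and compactly supported in $\cO$. The maps $x\mapsto T^{k_j(x)}x$ are injective, have disjoint images, and are locally affine on $\cO$. So $U^Y$ is smooth. The first term of $w_j$ contributes $O((N_3^3N_8)^rN^{-\kappa})=o(1)$ to $\|U^Y-U'\|_{C^r}$, and the second contributes $O(N^{-\infty})$. If $\theta(x)\ge1/2$, both cutoffs equal one, and $\lambda_j^2(a_j+w_j)=b_j$ as required.
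\end{proof}

\subsection{A Coboundary with a Localized Defect}
Let $U^I$ be the potential corresponding to the identity matrix $Y\equiv I$. Let $A=S(U^I)$ and $A_k(x)=A(T^{k-1}x)\cdots A(x)$. We call a smooth function \emph{moderate} if its $C^r$ norm is at most $e^{O(N_3)}$.

The transfer matrix of a good block is now the identity. So Lemma~\ref{sparse} gives $\|A_k(x)\|\le e^{O(N_3)}$ for $k\le N_7$. By the Leibniz rule, a derivative of $A_k$ of order at most $r$ is a sum of at most $k^r$ terms. Each is a product of at most $r+1$ such transfer matrices and at most $r$ factors of size $N^{O(1)}$. Thus
\begin{equation}\label{moderate}
A_k\text{ is moderate, uniformly in }k\le N_7 .
\end{equation}

Let $m_0=N_3^2$ and $m=11(2m_0+1)$. Let $\cQ'\subset\cQ$ be a cube of side $1/N_5$. Let $\chi_0:\T^d\to[0,1]$ be a bump adapted to $\cQ'$ that equals one on the concentric cube of half the size. The \emph{run} of $x\in\cQ'$ is the union of the blocks of $x,\tau x,\dots,\tau^{m-1}x$. Its length is $O(N_3^3)$, while returns to $\cQ'$ take more than $N_4$ steps. In particular, different runs are disjoint. Let
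\[
\chi=\chi_0\prod_{i=0}^{m-1}\zeta\big(\theta\circ\tau^i-\tfrac12\big),\qquad \chi_1=\zeta(\chi),\qquad\chi_2=\zeta\big(\chi-\tfrac12\big).
\]
If $g$ is smooth, then so is $\zeta(\theta-\frac12)\,g\circ\tau$, because $\tau$ is locally affine on $\cO$. By induction $\chi$ is smooth, and by the Leibniz rule its $C^r$ norm is $N^{O(1)}$. On the open set $\Omega=\{\chi>0\}$, all blocks of the run have $\theta>3/4$, and their lengths are locally constant. The function $\chi_1$ is compactly supported in $\Omega$, and $\chi_1=1$ wherever $\chi_2\ne0$. Finally,
\begin{equation}\label{reset}
\text{every orbit segment of length $N_7$ meets }\{\chi_2=1\}.
\end{equation}
Indeed, the segment visits $\{\chi_0=1\}$ at least once in every $N_6$ steps, and each of the $O(1)$ exceptional intervals of Lemma~\ref{sparse} meets at most one run. So one of these visits starts a run of good blocks.

\begin{lemma}\label{defect}
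There are smooth $\Phi,h:\T^d\to\SL(2,\R)$ with
\begin{equation}\label{Ah}
A(x)h(x)\Phi(x)=\Phi(Tx),
\end{equation}
where $h=\mathsf X_{11}(s_{11})\cdots\mathsf X_1(s_1)$, each $\mathsf X_i$ is $\sU$ or $\sL$, and the functions $s_i$ are moderate. Moreover, where $\chi_2=0$ we have $\mathsf X_{11}(\sigma s_{11})\cdots\mathsf X_1(\sigma s_1)=I$ for every $\sigma\in\R$.
\end{lemma}
\begin{proof}
Let
\[
P(x)=\sum_{k=1}^{N_7}\chi_2(T^{-k}x)\prod_{0<j<k}\big(1-\chi_2(T^{-j}x)\big)\;A_k(T^{-k}x)A_k(T^{-k}x)^\top ,
\]
and $P'=(1-\chi_2)P+\chi_2I$. By \eqref{reset}, $P(Tx)=A(x)P'(x)A(x)^\top$, and $P,P'$ are convex combinations of positive matrices of determinant one. So $\det P\ge1$ and $\det P'\ge1$. By \eqref{moderate}, $P$ and $P'$ are moderate.

Let $B=\left(\begin{smallmatrix}\alpha&\beta\\0&1/\alpha\end{smallmatrix}\right)$, $\alpha>0$, satisfy $BB^\top=P/\sqrt{\det P}$, and define $B'$ in the same way from $P'$. Both are moderate, and $B'=B$ where $\chi_2=0$. The matrix $B(Tx)^{-1}A(x)B'(x)$ is a rotation $\sR_{\phi(x)}$. All three factors are homotopic to constants, so the angle $\phi$ can be chosen as a moderate real function on $\T^d$.

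Next we correct the angle. Choose $c=2\pi(k\omega_1+k')$, with $k,k'\in\Z$, within $1/(2N_7)$ of $\int\phi$. By Lemma~\ref{orbits}(b) there is an integer $Z\le e^{O(N_3)}$ such that
\[
\phi_1=Z^{-1}\sum_{0\le j<Z}\phi\circ T^j-c
\]
satisfies $|\phi_1|\le1/N_7$. The function $\phi_1$ is moderate, because $\|T_*^j\|\le Z$. By \eqref{reset}, the equation $g\circ T=(1-\chi_2)g+\phi_1$ is solved by a sum of at most $N_7$ terms. The solution $g$ is moderate, and $|g|\le1$. Put $\vartheta=-\chi_2g$, so that $\phi_1+\vartheta=g\circ T-g$. A function differs from its Birkhoff average by a smooth additive coboundary. Hence $\phi+\vartheta=c+g_1\circ T-g_1$ with smooth $g_1$. Therefore \eqref{Ah} holds with
\[
h=B'\,\sR_\vartheta\,B^{-1},\qquad\Phi(x)=B(x)\,\sR_{2\pi kx_1+g_1(x)} .
\]

It remains to factor $h$. We use
\begin{gather*}
B=\sU(\alpha\beta-\alpha)\,\sL(\alpha^{-1}-1)\,\sU(1)\,\sL(\alpha-1),\\
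\sR_\vartheta=\sU(-\tan\tfrac\vartheta2)\,\sL(\sin\vartheta)\,\sU(-\tan\tfrac\vartheta2),
\end{gather*}
and the same formula for $B'$. This gives $4+3+4$ factors with moderate entries. Where $\chi_2=0$, the three middle entries vanish and the other factors cancel in pairs. This cancellation persists when all entries are multiplied by $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thmE}}
The defect $h$ is too large to be realized on one block, so we spread it over a run. Let $\Gamma=\Delta(2^{\chi_1})$ and $\sigma=\chi_14^{m_0(\chi_1-1)}$. Then
\[
\Gamma^{m_0}\,\sU(4^{-m_0}\chi_1s)\,\Gamma^{-m_0}=\sU(\sigma s),\qquad
\Gamma^{-m_0}\,\sL(4^{-m_0}\chi_1s)\,\Gamma^{m_0}=\sL(\sigma s).
\]
Apply these identities to the eleven factors in Lemma~\ref{defect}. We obtain matrix functions $Y_0,\dots,Y_{m-1}$, each equal to $\Gamma^{\pm1}$ or to some $\mathsf X_i(4^{-m_0}\chi_1s_i)$, such that
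\[
Y_{m-1}\cdots Y_0=\mathsf X_{11}(\sigma s_{11})\cdots\mathsf X_1(\sigma s_1)=h .
\]
The last equality holds where $\chi_2\ne0$ because $\sigma=1$ there, and where $\chi_2=0$ because both sides are $I$. The $s_i$ are moderate and $m_0=N_3^2$, so $\|4^{-m_0}s_i\|_{C^r}\le1$. Hence each $Y_i$ has $C^r$ norm $N^{O(1)}$ and upper left entry in $[1/2,2]$. Also $Y_i=I$ where $\chi_1=0$.

Define $Y(\tau^ix)=Y_i(x)$ for $x\in\Omega$, $0\le i<m$, and $Y=I$ elsewhere. On $\Omega$ the maps $\tau^i$ are injective, have disjoint images, and are locally equal to $T^k$ with $k\le N_4$. So $Y$ is admissible. Let $U_N^*=U^Y$ and $A^*=S(U_N^*)$. By Lemma~\ref{control}, $\|U_N^*-U_N\|_{C^r}\to0$.

Let $x\in\Omega$, and let $l(x)$ be the length of its run. By Lemma~\ref{control}, $A^*_l(x)=h(x)$ and $A_l(x)=I$. Since $h=I$ at the points of the run other than $x$, \eqref{Ah} gives
\begin{equation}\label{top}
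A_l^*(x)\Phi(x)=A_l(x)h(x)\Phi(x)=\Phi(T^lx).
\end{equation}
Set $\Phi^*(T^kx)=A_k^*(x)\Phi(x)$ for $x\in\Omega$, $0\le k<l(x)$, and $\Phi^*=\Phi$ outside these runs. If $\chi_1(x)=0$, then $A^*=A$ and $h=I$ on the run of $x$, so $\Phi^*=\Phi$ on it. Since $\chi_1$ is compactly supported in $\Omega$, the map $\Phi^*$ is smooth. Outside the runs we have $A^*=A$ and $h=I$. Together with \eqref{Ah} and \eqref{top}, this gives $A^*(x)\Phi^*(x)=\Phi^*(Tx)$ for all $x\in\T^d$.\qed

\section{Proofs of the Main Theorems}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thmC}]
It suffices to approximate $V$ in $C^r$ for each finite $r$. Apply Theorem~\ref{thmD} with $\kappa=r(10D)^9$, and then Theorem~\ref{thmE}.
\end{proof}

A coboundary corresponds to a collapsed gap. It is opened by the averaging argument of Moser and P\"oschel \cite{MP84}.

\begin{lemma}\label{open}
If $S(U)$ is a smooth coboundary, there is $W\in C^\infty$ such that $0\notin\Sigma_{U+\eps W}$ for all small $\eps>0$.
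\end{lemma}
\begin{proof}
Let $S(U(x))\Phi(x)=\Phi(Tx)$, and let $(\Psi_1,\Psi_2)$ be the first row of $\Phi$. It is also the second row of $\Phi\circ T$, and therefore
\[
\Phi(Tx)^{-1}S(U+\eps W)(x)\,\Phi(x)=I+\eps X(x),\qquad X=W\begin{pmatrix}\Psi_1\Psi_2&\Psi_2^2\\-\Psi_1^2&-\Psi_1\Psi_2\end{pmatrix}.
\]
Since $\det\Phi=1$, the direction $[\Psi_1:\Psi_2]$ is continuous and non-constant. So $\Psi_1^2$ and $\Psi_2^2$ are linearly independent, and we can choose $W$ with $\int W\Psi_1^2>0>\int W\Psi_2^2$. Then $\bar X=\int X$ has trace zero and negative determinant. In a suitable basis $\bar X=\diag(\lambda,-\lambda)$, with $\lambda>0$. Fix $n$ such that the averages of $X$ over $n$ steps are everywhere within $\lambda/10$ of $\bar X$ in this basis. The product over $n$ steps is $I+\eps\sum_{j<n}X\circ T^j+O(\eps^2)$. For small $\eps$ it preserves the cone $|v_2|\le|v_1|$ and multiplies $|v_1|$ there by at least $1+\eps n\lambda/2$. So the cocycle is uniformly hyperbolic, and Johnson's theorem applies.
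\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
(a) Openness is clear. For density we may assume $E=0$ and $r=\infty$. We use a theorem of Avila \cite[Theorem~2]{Avi11}. It states that if the base dynamics is not periodic on the support of the invariant measure, then the potentials with $L(V)>0$ are dense in every dense subspace of the continuous functions that carries a finer vector space topology. In particular they are dense in $C^\infty$. Let $V$ be such a potential. If $0\notin\Sigma_V$, there is nothing to prove. Otherwise apply Theorem~\ref{thmC} and Lemma~\ref{open}.

(b) By (a), a residual set of $V$ satisfies $E\notin\Sigma_{\lambda V}$ for all rational $E$ and all rational $\lambda\ne0$. For such $V$, the set $\{\lambda:\mathbb Q\cap\Sigma_{\lambda V}=\emptyset\}$ is a $G_\delta$ containing $\mathbb Q\setminus\{0\}$. For $\lambda$ in it, the compact set $\Sigma_{\lambda V}$ has empty interior. It has no isolated points, because it is the support of a measure without atoms.
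\end{proof}

To prove Theorem~\ref{thmB} we put a general cocycle into Schr\"odinger form. The main point is to find a projective section that is disjoint from its image; compare the curves constructed in \cite{BCJL09}.

\begin{lemma}\label{form}
Let $T$ be as in \eqref{shift}, and let $A$ be a smooth cocycle homotopic to a constant. There are smooth $V$ and $B$, with $\det B\equiv1$ or $\det B\equiv-1$, such that $B(Tx)^{-1}A(x)B(x)=S(V(x))$.
\end{lemma}
\begin{proof}
Lift the action of $A(x)$ on the projective line $\R/\pi\Z$ to increasing maps $\tilde A_x:\R\to\R$, continuously in $x$. Define $\mathcal F$ on $C(\T^d,\R)$ by $(\mathcal Fu)(Tx)=\tilde A_x(u(x))$. Then $\mathcal F^n0/n$ converges uniformly, as $n\to\pm\infty$, to the fibered rotation number $\varrho$ \cite{Her83}. Conjugation by $\sR_{2\pi x_1}$ changes $\varrho$ by an irrational multiple of $\pi$. Using this and the choice of lift, we may assume $0<\varrho<\pi$.

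Let $\mathcal G=\mathcal F^{-1}+\pi$. A composition of $i$ copies of $\mathcal F$ and $j$ copies of $\mathcal G$ maps $0$ to $i\varrho+j(\pi-\varrho)+o(i+j)$. So, for some $n$, every composition of length $n$ maps $0$ above $\pi$. The same holds for $\mathcal F-\eps$ and $\mathcal G-\eps$ if $\eps>0$ is small. These two maps are monotone and commute with addition of $\pi$. Hence the images of $0$ under their compositions tend to $+\infty$ uniformly with the length.

The pointwise minimum $u$ of all these images, including $0$ itself, is thus continuous. Both maps commute with minima, so $\mathcal Fu\ge u+\eps$ and $\mathcal Gu\ge u+\eps$. Therefore $u<\mathcal Fu<u+\pi$. By approximation we may take $u$ smooth.

Let $e=e^g(\cos u,\sin u)^\top$, and let $B(x)$ have the columns $-A(T^{-1}x)e(T^{-1}x)$ and $e(x)$. They are linearly independent. The condition $|\det B|=1$ has the form $g+g\circ T^{-1}=g_0$, with $g_0$ smooth. It has a smooth solution $g$, because $|1+e^{2\pi ik\cdot\omega}|\ge\|2k\cdot\omega\|$. The matrix $B(Tx)^{-1}A(x)B(x)$ then has determinant one and second column $(-1,0)^\top$, so it has the required form.
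\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Openness is standard. Given $A$, take $V$ and $B$ from Lemma~\ref{form}. By Theorem~\ref{thmA}(a) there are $V_k\to V$ in $C^\infty$ with $0\notin\Sigma_{V_k}$. The cocycles $B(Tx)S(V_k(x))B(x)^{-1}$ are uniformly hyperbolic and converge to $A$.
\end{proof}

\begin{thebibliography}{BCJL09}
\bibitem[Avi11]{Avi11} A. Avila, \emph{Density of positive Lyapunov exponents for $\SL(2,\R)$-cocycles}, J. Amer. Math. Soc. 24 (2011); arXiv:1004.4349.
\bibitem[ABD09]{ABD09} A. Avila, J. Bochi, D. Damanik, \emph{Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts}, Duke Math. J. 146 (2009).
\bibitem[AJ09]{AJ09} A. Avila, S. Jitomirskaya, \emph{The Ten Martini Problem}, Ann. of Math. 170 (2009).
\bibitem[BCJL09]{BCJL09} F. B\'eguin, S. Crovisier, T. J\"ager, F. Le Roux, \emph{Denjoy constructions for fibered homeomorphisms of the torus}, Trans. Amer. Math. Soc. 361 (2009).
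\bibitem[CG17]{CG17} A. Cai, L. Ge, \emph{Reducibility of finitely differentiable quasi-periodic cocycles and its spectral applications}, arXiv:1712.09041.
\bibitem[Cha08]{Cha08} J. Chan, \emph{Method of variations of potential of quasi-periodic Schr\"odinger equations}, Geom. Funct. Anal. 17 (2008).
\bibitem[Chu12]{Chu12} V. Chulaevsky, \emph{Anderson localization for generic deterministic operators}, J. Funct. Anal. 262 (2012); arXiv:1101.4892.
\bibitem[CS89]{CS89} V. Chulaevsky, Ya. Sinai, \emph{Anderson localization for the 1-D discrete Schr\"odinger operator with two-frequency potential}, Comm. Math. Phys. 125 (1989).
\bibitem[DF22]{DF22} D. Damanik, J. Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators, I. General Theory}, Amer. Math. Soc., 2022.
\bibitem[DK89]{DK89} H. von Dreifus, A. Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. 124 (1989).
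\bibitem[Eli92]{Eli92} L. H. Eliasson, \emph{Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992).
\bibitem[FJ00]{FJ00} R. Fabbri, R. Johnson, \emph{Genericity of exponential dichotomy for two-dimensional differential systems}, Ann. Mat. Pura Appl. 178 (2000).
\bibitem[GJY26]{GJY26} L. Ge, S. Jitomirskaya, J. You, \emph{The supercritical Ten Martini Problem}, arXiv:2611.13068.
\bibitem[GS11]{GS11} M. Goldstein, W. Schlag, \emph{On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations}, Ann. of Math. 173 (2011).
\bibitem[GSV19]{GSV19} M. Goldstein, W. Schlag, M. Voda, \emph{On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling}, Invent. Math. 217 (2019).
\bibitem[GTS07]{GTS07} S. Gonchenko, D. Turaev, L. Shilnikov, \emph{Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps}, Nonlinearity 20 (2007).
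\bibitem[HSY26]{HSY26} R. Han, W. Schlag, F. Yang, \emph{Cantor spectrum at a fixed Diophantine frequency}, arXiv:2611.31904.
\bibitem[Her83]{Her83} M. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983).
\bibitem[Kr\"u12]{Kru12} H. Kr\"uger, \emph{The spectrum of skew-shift Schr\"odinger operators contains intervals}, J. Funct. Anal. 262 (2012).
\bibitem[MP84]{MP84} J. Moser, J. P\"oschel, \emph{An extension of a result by Dinaburg and Sinai on quasi-periodic potentials}, Comment. Math. Helv. 59 (1984).
\bibitem[Pia26]{Pia26} D. Piao, \emph{On the genericity of the spectrum intervalization for multi-frequency quasiperiodic Schr\"odinger operators}, arXiv:2602.07445.
\bibitem[SW86]{SW86} B. Simon, T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986).
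\bibitem[WY13]{WY13} Y. Wang, J. You, \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles}, Duke Math. J. 162 (2013).
\bibitem[WZ17]{WZ17} Y. Wang, Z. Zhang, \emph{Cantor spectrum for a class of $C^2$ quasiperiodic Schr\"odinger operators}, Int. Math. Res. Not. (2017); arXiv:1410.0101.
\end{thebibliography}
\end{document}
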